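# Sharp Failure of Mass Conservation for Renormalized Solutions of the Boltzmann Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that renormalized solutions of the three-dimensional Boltzmann equation can create mass. For hard spheres and a family of cutoff hard potentials, every continuous datum with Gaussian decay, including the vacuum, launches renormalized solutions of finite mass, energy and entropy that violate all the conservation laws and the $H$-theorem. Their densities belong to $L_t^\infty L_x^q$ for every $q<2$, and this range is sharp. The result follows from an $h$-principle: a regular function is a strong limit of renormalized solutions if and only if it is a supersolution. In particular, the renormalized equation, without the entropy inequality, has neither weak–strong uniqueness nor sequential stability.

**Contents.** 1. Introduction. 2. Supersolutions and Decomposition of the Defect. 3. Construction of the Perturbation. 4. Estimates for the New Defect. 5. Removal of the Defect via a Monotone Iteration. 6. Proof of the Main Theorems. Appendix A. Collision Estimates.

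## 1. Introduction

This paper concerns the Boltzmann equation

$$
(\partial_t+v\cdot\nabla_x)f=Q(f,f),\qquad f(0,x,v)=f_0(x,v),\tag{1.1}
$$

for a density $f\ge0$ on $Z=[0,T]\times\Omega\times\mathbb R^3$. The spatial domain $\Omega$ is $\mathbb R^3$ or $\mathbb T^3=(\mathbb R/\mathbb Z)^3$. On the torus, all weights in $x$ are to be omitted. We write $Q=Q^+-Q^-$, with

$$
Q^+(f,g)=\int_{\mathbb R^3}\int_{\mathbb S^2}f(v')g(u')B\,d\omega\,du,\qquad Q^-(f,g)=fA[g],\qquad A[g]=\int_{\mathbb R^3}\int_{\mathbb S^2}g(u)B\,d\omega\,du,
$$

where $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+((v-u)\cdot\omega)\omega$. The kernel is

$$
B=|v-u|^{\gamma-1}|(v-u)\cdot\omega|,\qquad 0\le\gamma\le1,\tag{1.2}
$$

and $\gamma=1$ is the hard-sphere gas. We abbreviate $D=\partial_t+v\cdot\nabla_x$ and $g^\#(t,x,v)=g(t,x+tv,v)$.

For large data, the physical bounds

$$
\sup_{0\le t\le T}\iint f\,\bigl(1+|x|^2+|v|^2+|\ln f|\bigr)\,dx\,dv<\infty\tag{1.3}
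$$

do not make $Q^\pm(f,f)$ locally integrable. DiPerna and Lions [DL89] overcame this by renormalizing the equation. A nonnegative $f\in C([0,T];L^1_{x,v})$ satisfying (1.3) is a *renormalized solution* if $Q^\pm(f,f)/(1+f)\in L^1_{\rm loc}(Z)$ and

$$
D\beta(f)=\beta'(f)\,Q(f,f)\quad\text{in distributions}\tag{1.4}
$$

for all $\beta\in C^1([0,\infty))$ with $|\beta'(z)|\lesssim(1+z)^{-1}$. Such a solution is also a *mild solution* [DL89, Section II]. This means that for almost every $(x,v)$, the functions $Q^\pm(f,f)^\#$ are integrable in time and $f^\#$ is absolutely continuous with derivative $Q(f,f)^\#$.

DiPerna and Lions constructed global renormalized solutions as limits of approximate solutions. These limits have further properties. They satisfy the continuity equation, conserve total momentum, and obey the energy and entropy inequalities [DL89, DL91]. They coincide with a strong solution when one exists [Lio94], and they satisfy the local momentum balance up to a defect measure [LM01]. We refer to [Vil02] for a survey.

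All of these properties are derived through the approximation. It is natural to ask whether they follow from the equation itself. For entropy-dissipating reaction–diffusion systems the corresponding answer is positive, and Fischer [Fis17] proved weak–strong uniqueness for all renormalized solutions. For (1.1), to our knowledge, even the most basic case was undecided: must a renormalized solution conserve mass, and must it vanish if $f_0=0$?

The closest earlier examples all conserve mass. Wennberg [Wen99] and Lu and Wennberg [LW02] found spatially homogeneous solutions with increasing energy. Two recent preprints [Ope26a, Ope26b] give distinct hard-sphere solutions with a common, specially constructed datum. Those solutions satisfy the entropy inequality and the continuity equation.

We answer the question in the negative and identify the integrability at which conservation of mass is lost.

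**Theorem 1.1.** *Let $T>0$, and let $f_0$ be continuous with $0\le f_0\lesssim e^{-c(|v|^2+|x|)}$ for some $c>0$. The choice $f_0=0$ is allowed. For every $K>0$ there is a renormalized solution of (1.1) on $[0,T]$ such that the four quantities*

$$
\iint f(T),\qquad\iint v_1f(T),\qquad\iint|v|^2f(T),\qquad\iint f(T)\ln f(T)
$$

*all exceed $K$. Moreover, $f\in C([0,T];L^{10/9}_{x,v})$ and, for some $c'>0$,*

$$
\int_{\mathbb R^3}e^{c'|v|^2}f\,dv\in L^\infty(0,T;L^q(\Omega))\quad\text{for every }q\in[1,2),\tag{1.5}
$$

$$
(1+f)^{-\theta}\,Q^\pm(f,f)\in L^1(Z)\quad\text{for every }\theta>0.\tag{1.6}
$$

*Equation (1.4) holds for every $\beta\in C^1$ with $|\beta'(z)|\lesssim(1+z)^{-\theta}$ for some $\theta>0$.*

*Both ranges are sharp. A renormalized solution satisfying (1.5) with $q=2$, or (1.6) with $\theta=0$, obeys the continuity equation and has constant mass.*

Theorem 1.1 comes from a description of the regular functions in the closure of the set of renormalized solutions. We call $F\ge0$ *regular* if $F$ is continuous on $Z$, its derivative $DF$ along characteristics exists and is continuous, and $F+|DF|\lesssim e^{-c(|v|^2+|x|)}$ for some $c>0$.

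**Theorem 1.2.** *For a regular function $F$, the following are equivalent.*

*(i) $DF\ge Q(F,F)$ on $Z$.*

*(ii) There are renormalized solutions $f_n$ with $f_n(0)=F(0)$ and $\sup_t\iint\langle v\rangle^2|f_n-F|\,dx\,dv\to0$.*

*When (i) holds, the $f_n$ can be chosen to satisfy $f_n\ge F$, (1.5) and (1.6), to obey (1.3) uniformly in $n$, and to converge to $F$ in $C([0,T];L^{10/9}_{x,v})$.*

**Remark 1.3.** By [DL89], the solutions of Theorem 1.1 can be continued past $T$ as global renormalized solutions. Thus each of these data has infinitely many global renormalized solutions. Weak–strong uniqueness fails in this class at the vacuum and, on the torus, at every Maxwellian. The case $f_0=0$ is a kinetic counterpart of the Euler flows of Scheffer [Sch93] and Shnirelman [Shn97], which start from rest without any force.

**Remark 1.4.** The stability theorem of [DL89] uses a uniform bound on the entropy dissipation in addition to (1.3). Theorem 1.2 shows that this bound cannot be removed, even for strongly convergent sequences. For instance, on the torus $F=te^{-|v|^2}$ is a strong limit of renormalized solutions with zero data, but it is not a solution.

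**Remark 1.5.** For large $K$, our solutions violate the entropy inequality and do not arise from the approximation procedure of [DL89]. We make no claim about local conservation of momentum or energy for the solutions produced by that procedure.

### 1.1. Outline of the Proof

We start from a supersolution $F$, whose *defect*

$$
S[F]=DF-Q(F,F)
$$

is nonnegative. We construct supersolutions $F=F_0\le F_1\le\cdots$ with the same datum and with the following properties.

**(a) Summable increments.** The differences $F_n-F_{n-1}$ are summable in the norms of Theorem 1.2.

**(b) Concentration of the defect.** The defect $S[F_n]$ is small in $L^1$ outside a set $V_n$ of velocities, where $\sum_n|V_n|<\infty$.

The total mass of $S[F_n]$ does not tend to zero. Nevertheless, (b) makes the defect disappear along almost every characteristic, and this is all that the renormalized equation detects. There are three ingredients.

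**(1) Replacing a source by collisions.** We add a gas $w$ of density about $M^2$ on thin parallel sheets of volume fraction $M^{-4}$. Its density is small in $L^q$ for $q<2$, while $Q^+(w,w)$ is of order one on average. This gain term supplies a prescribed part of $S[F]$. The velocities of $w$ are almost tangent to the moving sheets, so the new defect $Q^-(w,w)$ lives on a very small set of velocities. Schematically, successive generations satisfy

$$
Q^+(w_1,w_1)\approx S[F],\qquad Q^+(w_{n+1},w_{n+1})\approx Q^-(w_n,w_n).
$$

Each collision conserves mass, but the infinite chain does not.

**(2) Averaging across the sheets.** Most scattered particles cross many sheets and feel only the average of $Q^+(w,w)$. The oscillating part is removed by an explicit corrector. This corrector is large for nearly tangential velocities, but small in $L^1+L^\infty$ as a function of the normal velocity. A sliced form of Carleman's representation [Car57] shows that this norm controls the gain term.

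**(3) Keeping the defect nonnegative.** Additional loss terms have a favorable sign. The remaining gain terms are absorbed by a Gaussian barrier whose exponent decreases in time, a classical device for hard spheres [Lan75]. No nonlinear equation has to be solved, and the limit is taken by monotone convergence.

The scheme is modeled on convex integration. Removing a defect one elementary piece at a time goes back to Nash [Nas54], and was brought to fluid equations by De Lellis and Székelyhidi [DS09]. Concentrated building blocks with a quadratic effect of order one were used by Buckmaster and Vicol [BV19] and by Modena and Székelyhidi [MS18].

## 2. Supersolutions and Decomposition of the Defect

In this section we fix the function spaces, state two collision estimates, and split a defect into elementary sources.

### 2.1. Weights and Collision Bounds

Write $\langle v\rangle^2=1+|v|^2$ and $v=(\bar v,v_3)\in\mathbb R^2\times\mathbb R$. For a parameter $\lambda>0$, set

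$$
m(t,x,v)=\sigma(x)\,e^{-\lambda(2-t/T)\langle v\rangle^2},
$$

where $\sigma=1$ on $\mathbb T^3$ and $\sigma=e^{-\lambda\langle x\rangle/T}$ on $\mathbb R^3$. Since $|v|\le\langle v\rangle^2/2$, we have

$$
c_1\langle v\rangle^2m\le Dm\le3c_1\langle v\rangle^2m,\qquad c_1=\frac{\lambda}{2T}.\tag{2.1}
$$

Let $\mathcal S$ be the set of regular functions $F$ with

$$
F\lesssim m,\qquad |DF|\lesssim\langle v\rangle^2m,\qquad S[F]\ge0,
$$

where the constants may depend on $F$. Every regular supersolution belongs to $\mathcal S$ once $\lambda$ is small enough. For $F\in\mathcal S$, dominated convergence shows that $S[F]$ is continuous. It is also integrable on $Z$.

For $1\le q<2$, define

$$
\varrho[g]=\int_{\mathbb R^3}|g|\,m^{-1/2}dv,\qquad
\|g\|_{X_q}=\sup_{0\le t\le T}\Bigl(\|g\|_{L^{10/9}_{x,v}}+\|\varrho[g]\|_{L^1_x}+\|\varrho[g]\|_{L^q_x}\Bigr).
$$

Then $\|g\|_{X_q}\le2\|g\|_{X_{q'}}$ for $q\le q'$. Since $|v-u|\le\langle v\rangle\langle u\rangle$, for $g\ge0$ we have

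$$
A[g]=2\pi\int|v-u|^\gamma g(u)\,du\lesssim\langle v\rangle\varrho[g].\tag{2.2}
$$

For a function $r=r(v_3)$, let $\|r\|_*$ be its norm in $L^1(\mathbb R)+L^\infty(\mathbb R)$. For a $1$-periodic function $g$, put $[g]=\int_0^1g$. If $r,g\ge0$, $s>0$ and $k\ge0$, then

$$
\int_{\mathbb R^3}r(v_3)\langle v\rangle^km^s\,dv\lesssim\|r\|_*\,\sigma^s,\qquad
\int_\Omega g(Mx_3-y_0)\,\sigma^s\,dx\lesssim[g],\tag{2.3}
$$

uniformly in $M\in\mathbb N$ and $y_0\in\mathbb R$. The second bound holds because $\sigma$ is comparable to a constant on each unit cube.

The next two lemmas are proved in Appendix A.

**Lemma 2.1 (Gain estimates).** *The form $Q^+$ is symmetric. For nonnegative functions $r_1,r_2$ of $v_3$ and $R\ge1$,*

$$
Q^+(r_1m,r_2m)\lesssim\|r_1\|_*\|r_2\|_*\langle v\rangle m,\tag{2.4}
$$

$$
Q^+(r_11_{\{|v|\le R\}},r_2m)\le C_R\|r_1\|_{L^1}\|r_2\|_*\,m.\tag{2.5}
$$

Fix a nonnegative $\eta\in C_c^\infty(\mathbb R^2)$, supported in the unit disc, with $\eta(0)>0$. Fix also a nonnegative $\chi\in C_c^\infty((-\frac12,\frac12))$ with $\int\chi^4=1$. For $\xi\in\mathbb R^3$, $\delta>0$ and $M\in\mathbb N$, set

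$$
\mu_M(v)=\eta\Bigl(\frac{\bar v-\bar\xi}{\delta}\Bigr)\,M^9\chi^4\bigl(M^9(v_3-\xi_3)\bigr).\tag{2.6}
$$

**Lemma 2.2 (Nearly planar profiles).** *There is a nonnegative, nonzero $\Psi\in C_c(\mathbb R^3)$ such that, for each fixed $\xi$ and $\delta$,*

$$
d_M:=\sup_v\Bigl|Q^+(\mu_M,\mu_M)(v)-\delta^{1+\gamma}\Psi\Bigl(\frac{v-\xi}{\delta}\Bigr)\Bigr|\longrightarrow0\qquad(M\to\infty).
$$

*The functions $Q^+(\mu_M,\mu_M)$ are uniformly bounded and supported in a fixed ball. Moreover, $A[\mu_M]\ge c_0$ for a constant $c_0>0$ independent of $M$.*

### 2.2. Elementary Sources

An *elementary source* is a function

$$
P(t,x,v)=\alpha(t,x)^6\,\delta^{1+\gamma}\Psi\Bigl(\frac{v-\xi}{\delta}\Bigr),\qquad0\le\alpha\in C_c^\infty((0,T)\times\Omega).\tag{2.7}
$$

**Lemma 2.3 (Decomposition).** *Let $S\ge0$ be continuous and integrable on $Z$, and let $\varepsilon>0$. There are elementary sources $P_1,\dots,P_J$ such that $\sum_jP_j\le S$ and $\|S-\sum_jP_j\|_{L^1(Z)}<\varepsilon$.*

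*Proof.* Choose $\varepsilon_1>0$ and a continuous cutoff $0\le\chi_0\le1$, compactly supported in $(0,T)\times\Omega\times\mathbb R^3$, so that

$$
S_1=\chi_0\,(S-2\varepsilon_1)_+
$$

is within $\varepsilon/2$ of $S$ in $L^1$. By continuity, $S\ge S_1+\varepsilon_1$ on a compact neighborhood $U\subset(0,T)\times\Omega\times\mathbb R^3$ of $\operatorname{supp}S_1$.

Let $\alpha_0\ge0$ be a nonzero smooth bump on $\mathbb R^4$. Convolve $S_1$ with the multiple of $\alpha_0(t/\delta,x/\delta)^6\Psi(v/\delta)$ that has integral one, and replace the convolution by a Riemann sum. Every term of this sum is an elementary source.

If $\delta$ is small and the mesh is then fine enough, the sum is supported in $U$ and is as close to $S_1$ as we wish in the uniform norm. A uniform error below $\min\{\varepsilon_1,\varepsilon/(2|U|)\}$ gives both conclusions. ∎

## 3. Construction of the Perturbation

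The following proposition removes one elementary source from the defect, except on a small set of velocities. Its proof occupies this section and the next.

**Proposition 3.1.** *Let $F\in\mathcal S$, and let $P\le S[F]$ be an elementary source. For all large $M\in\mathbb N$ there are $F^M\in\mathcal S$ and a compact set $V^M\subset\mathbb R^3$ such that $F^M\ge F$, $F^M(0)=F(0)$, and*

$$
\mathcal E^M:=S[F^M]-S[F]+P\ge0\quad\text{on }Z.\tag{3.1}
$$

*For every $q\in[1,2)$, as $M\to\infty$,*

$$
|V^M|+\|F^M-F\|_{X_q}+\int_Z1_{\{v\notin V^M\}}\,\mathcal E^M\longrightarrow0.\tag{3.2}
$$

We shall take $F^M=F+w+h$, with a principal part $w$ and a corrector $h$. In Sections 3 and 4, constants may depend on $F$ and $P$, but never on $M$. The data $\alpha,\xi,\delta$ are those of (2.7), and $V^M=\operatorname{supp}\mu_M$.

### 3.1. The Principal Part

Let $\psi$ be the $1$-periodic function equal to $M\chi(M^4y)$ for $|y|\le\frac12$. Then

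$$
[\psi^4]=1,\qquad[\psi^k]\lesssim M^{k-4}\ \ (k>0),\qquad\psi\lesssim M,\qquad|\psi'|\lesssim M^5.\tag{3.3}
$$

Lower-order terms will be bounded by

$$
\phi=d_M\psi^4+\psi^3+\psi+M^{-1},
$$

which satisfies $\psi^2\le\phi\lesssim M^4$ and $[\phi]\to0$. Unless another argument is displayed, $\psi$ and $\phi$ are evaluated at the phase

$$
y=M(x_3-\xi_3t).
$$

Fix $R\ge1$ such that every $V^M$ lies in $\{|v|\le R\}$ and, if $\Omega=\mathbb R^3$, the support of $\alpha$ lies in $\{|x|\le R\}$. On the torus put $\zeta=1$. On $\mathbb R^3$ put $\zeta=\zeta_0(|x|-Rt)$, where $\zeta_0$ is smooth and nonincreasing, equals $1$ on $(-\infty,R]$, and vanishes on $[R+1,\infty)$. In both cases $\zeta$ has compact support in $[0,T]\times\Omega$, equals $1$ on $\operatorname{supp}\alpha$, and satisfies $D\zeta\ge0$ for $|v|\le R$.

We define

$$
w=W(t,x)\,\mu_M(v),\qquad W=\alpha^3\psi^2+C_*\,t\,\zeta\,(\psi+M^{-1}).\tag{3.4}
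$$

The second term in $W$ keeps the defect of $w$ nonnegative at the edges of the sheets, where the loss term is weak.

**Lemma 3.2.** *There is a choice of $C_*>0$ such that, for all large $M$,*

$$
Dw+wA[w]\ge0,\tag{3.5}
$$

$$
W\lesssim t\zeta\phi,\qquad|Q^+(w,w)-\psi^4P|\lesssim t\phi m.\tag{3.6}
$$

*Proof.* **1. The sign condition (3.5).** Since $A[w]\ge c_0W$, it suffices to prove $DW+c_0W^2\ge0$ for $v\in V^M$. There,

$$
|Dy|=M|v_3-\xi_3|\le M^{-8}.
$$

By (3.3), the terms in which $D$ falls on $\psi$ are $O(M^{-2}\zeta)$. Using $D\zeta\ge0$, we obtain

$$
DW\ge-C\alpha^2\psi^2+C_*\zeta(\psi+M^{-1})-C'M^{-2}\zeta,
$$

where $C$ is independent of $C_*$. By Young's inequality, we can fix $C_*$ so that

$$
C\alpha^2\psi^2=C(\alpha^6\psi^4)^{1/3}(\zeta\psi)^{2/3}\le c_0\alpha^6\psi^4+C_*\zeta\psi.
$$

For large $M$ we also have $C'M^{-2}\le C_*M^{-1}$. Hence $DW\ge-c_0\alpha^6\psi^4\ge-c_0W^2$.

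**2. The bounds (3.6).** Since $\alpha$ vanishes near $t=0$, we have $\alpha\lesssim t\zeta$. It follows that

$$
W\lesssim t\zeta\phi,\qquad0\le W^2-\alpha^6\psi^4\lesssim t\zeta\phi.
$$

Now write

$$
Q^+(w,w)-\psi^4P=(W^2-\alpha^6\psi^4)\,Q^+(\mu_M,\mu_M)+\alpha^6\psi^4\Bigl(Q^+(\mu_M,\mu_M)-\delta^{1+\gamma}\Psi\bigl(\tfrac{v-\xi}\delta\bigr)\Bigr).
$$

By Lemma 2.2, both terms are $O(t\phi)$. They are supported in a fixed compact subset of $Z$, on which $m$ is bounded below. This proves (3.6). ∎

### 3.2. The Corrector

For a smooth $1$-periodic $g\ge0$, set

$$
I_g(t,x,v)=\int_0^t\Bigl(g\bigl(M(x_3-tv_3)+Ms(v_3-\xi_3)\bigr)-[g]\Bigr)ds.
$$

Since $D(x_3-tv_3)=0$, we have $DI_g=g(y)-[g]$. The integral of $g-[g]$ over any interval is at most $[g]$ in absolute value. Together with the trivial bound $|I_g|\le T\|g\|_\infty$, this gives

$$
|I_{\psi^4}|+|I_\phi|\lesssim r(v_3):=\min\Bigl\{M^4,\frac1{M|v_3-\xi_3|}\Bigr\}.\tag{3.7}
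$$

Splitting $r$ at $|v_3-\xi_3|=1$, we find

$$
\|r\|_*\lesssim\frac{\ln M}M,\qquad\text{so that}\qquad\kappa:=\|r\|_*+[\phi]\longrightarrow0.\tag{3.8}
$$

**Lemma 3.3.** *For large $M$ there is a continuous function $h$, with $Dh$ continuous, such that*

$$
0\le h\lesssim t(r+\kappa)m,\tag{3.9}
$$

$$
|Dh-(\psi^4-1)P|\lesssim(\phi+r+\kappa)\langle v\rangle^2m,\tag{3.10}
$$

$$
Dh+P\ge Q^+(w,w)+2Q^+(w,F+h)+Q^+(h,2F+h).\tag{3.11}
$$

*Proof.* **1. The oscillating gain terms.** Suppose that a function $h$ satisfies

$$
0\le h\le\tilde r(v_3)\,m\quad\text{with}\quad\|\tilde r\|_*\le1.\tag{3.12}
$$

Then (2.5) gives $Q^+(\mu_M,F+h)\lesssim m$. By (3.6), there is a constant $C_1$, the same for all such $h$, for which

$$
Q^+(w,w)+2Q^+(w,F+h)\le\psi^4P+C_1t\phi m.\tag{3.13}
$$

**2. Removal of the oscillations.** We have $P\lesssim tm$ and $|DP|\lesssim m\le D(tm)$. By (3.7), we can therefore fix $C_2$ such that

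$$
P|I_{\psi^4}|+C_1tm|I_\phi|\le C_2\,r\,tm,\qquad|DP||I_{\psi^4}|+C_1D(tm)|I_\phi|\le C_2\,r\,D(tm).
$$

Put

$$
h_1=PI_{\psi^4}+C_1tm\,I_\phi+C_2\,r\,tm.
$$

Then $0\le h_1\le2C_2\,r\,tm$. Since $Dr=0$,

$$
Dh_1=(\psi^4-1)P+C_1tm(\phi-[\phi])+e,\qquad0\le e\le2C_2\,r\,D(tm).\tag{3.14}
$$

**3. The Gaussian barrier.** For a constant $L\ge1$ to be chosen, let

$$
h_2=\kappa(e^{Lt}-1)m,\qquad h=h_1+h_2.
$$

For each fixed $L$, (3.8) shows that (3.12) holds once $M$ is large. By (2.1),

$$
h_2\ge\kappa tm,\qquad Dh_2\ge(L+c_1\langle v\rangle^2)h_2.
$$

At time $t$, the quotient $h/m$ is bounded by a function of $v_3$ whose $\|\cdot\|_*$ norm is at most $(2C_2+1)\kappa(e^{Lt}-1)$. Thus (2.4) and (3.12) give

$$
Q^+(h,2F+h)\le C_3\langle v\rangle h_2,
$$

with $C_3$ independent of $L$.

Choose $L$ so that $L+c_1\langle v\rangle^2\ge(C_1+C_3)\langle v\rangle$ for all $v$. Then

$$
Dh_2\ge C_1tm[\phi]+Q^+(h,2F+h).
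$$

Adding (3.14) and using (3.13) proves (3.11). With $L$ now fixed, (3.9) and (3.10) follow from the formulas for $h_1$ and $h_2$ and from (2.1). ∎

## 4. Estimates for the New Defect

We now prove Proposition 3.1 for $F^M=F+w+h$. This function is regular, and it satisfies $F^M\ge F$ and $F^M(0)=F(0)$. It obeys the size conditions in the definition of $\mathcal S$, with constants depending on $M$. Also $|V^M|\lesssim M^{-9}$.

### 4.1. Sign of the Defect

Expanding the collision operator and using the symmetry of $Q^+$, we get

$$
\begin{aligned}
\mathcal E^M={}&\bigl(Dw+wA[w]\bigr)\\
&+\bigl(Dh+P-Q^+(w,w)-2Q^+(w,F+h)-Q^+(h,2F+h)\bigr)\\
&+FA[w+h]+wA[F+h]+hA[F^M].
\end{aligned}\tag{4.1}
$$

The first line is nonnegative by (3.5), and the second by (3.11). Every term in the third line is nonnegative. This proves (3.1). Since $P\le S[F]$, it follows that $F^M\in\mathcal S$.

### 4.2. Size of the Defect outside $V^M$

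For $v\notin V^M$, both $w$ and $Dw$ vanish. Dropping two nonpositive terms from (4.1), we obtain

$$
\mathcal E^M\le|Dh-(\psi^4-1)P|+|\psi^4P-Q^+(w,w)|+FA[w+h]+hA[F^M].
$$

By (2.3), (3.6) and (3.9),

$$
\varrho[w]\lesssim W\lesssim\phi,\qquad\varrho[h]\lesssim\kappa\,\sigma^{1/2},\qquad\varrho[F]\lesssim1.\tag{4.2}
$$

Combining these bounds with (2.2), (3.6), (3.9) and (3.10) yields

$$
0\le\mathcal E^M\lesssim\bigl(\phi+(r+\kappa)(1+\phi)\bigr)\langle v\rangle^2m\qquad(v\notin V^M).
$$

Here $\phi$ depends only on $(t,x)$, and $r$ only on $v_3$. By (2.3), the integral of the right-hand side over $Z$ is $O(\kappa)$, which tends to zero.

### 4.3. Size of the Perturbation

By (2.3) and (3.3), for $1\le q<2$,

$$
\sup_t\|W\|_{L^q_x}\lesssim M^{2-4/q}+M^{-1}\longrightarrow0.\tag{4.3}
$$

Together with (4.2), this shows that $\varrho[w+h]\to0$ in $L^1_x\cap L^q_x$, uniformly in time.

Next, $\|\mu_M\|_{L^{10/9}}\lesssim M^{9/10}$. Hence (4.3) with $q=10/9$ gives

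$$
\sup_t\|w\|_{L^{10/9}_{x,v}}\lesssim M^{-1/10}.
$$

Finally, $r^{10/9}\le M^{4/9}r$, so (2.3), (3.8) and (3.9) imply

$$
\sup_t\|h\|_{L^{10/9}_{x,v}}^{10/9}\lesssim M^{4/9}\|r\|_*+\kappa^{10/9}\longrightarrow0.
$$

This proves (3.2), and with it Proposition 3.1. ∎

## 5. Removal of the Defect via a Monotone Iteration

We first combine finitely many applications of Proposition 3.1 into one stage. We then iterate and pass to the limit along characteristics.

**Lemma 5.1.** *Let $F\in\mathcal S$, $q\in[1,2)$ and $\varepsilon>0$. There are $\widetilde F\in\mathcal S$ and a compact set $V\subset\mathbb R^3$ such that $\widetilde F\ge F$, $\widetilde F(0)=F(0)$, and*

$$
|V|+\|\widetilde F-F\|_{X_q}+\int_Z1_{\{v\notin V\}}\,S[\widetilde F]<\varepsilon.
$$

*Proof.* Apply Lemma 2.3 to $S[F]$ with tolerance $\varepsilon/2$. Starting from $G_0=F$, obtain $G_j$ and $V^{(j)}$ by applying Proposition 3.1 to $G_{j-1}$ and $P_j$. Each application is allowed, because (3.1) gives inductively

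$$
S[G_{j-1}]\ge S[F]-\sum_{i<j}P_i\ge P_j.
$$

At each step, take $M$ so large that the quantity in (3.2) is below $\varepsilon/(2J)$. Put $\widetilde F=G_J$ and $V=\bigcup_jV^{(j)}$. The conclusion follows from the identity

$$
S[\widetilde F]=\Bigl(S[F]-\sum_jP_j\Bigr)+\sum_j\bigl(S[G_j]-S[G_{j-1}]+P_j\bigr),
$$

in which every summand is nonnegative. ∎

**Proposition 5.2.** *Let $F\in\mathcal S$ and $\varepsilon\in(0,1]$. There is a renormalized solution $f\ge F$ with $f(0)=F(0)$ and $\|f-F\|_{X_1}\le\varepsilon$. It belongs to $C([0,T];L^{10/9}_{x,v})$ and satisfies (1.5) and (1.6). Equation (1.4) holds whenever $|\beta'(z)|\lesssim(1+z)^{-\theta}$ for some $\theta>0$. The bound (1.3) is uniform in $\varepsilon$.*

*Proof.* **1. The limit.** Let $F_0=F$ and $q_n=2-1/n$. Lemma 5.1 provides an increasing sequence $F_n\in\mathcal S$ with datum $F(0)$, and sets $V_n$, such that

$$
|V_n|+\|F_n-F_{n-1}\|_{X_{q_n}}+\int_Z1_{\{v\notin V_n\}}S[F_n]\le2^{-n-1}\varepsilon\qquad(n\ge1).\tag{5.1}
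$$

Put $f=\sup_nF_n$. Then $F_n\to f$ in $X_q$ for every $q<2$, and $\|f-F\|_{X_1}\le\varepsilon$. In particular, $f\in C([0,T];L^1\cap L^{10/9})$, and (1.5) holds with $c'=\lambda/2$.

The bound (1.3), uniformly in $\varepsilon$, follows from $1+|x|^2+|v|^2\lesssim m^{-1/2}$ and

$$
f|\ln f|\lesssim f^{10/9}+f^{1/2}\le f^{10/9}+fm^{-1/2}+m^{1/2}.
$$

**2. The equation along characteristics.** By (5.1) and the Borel–Cantelli lemma, almost every $v$ lies in only finitely many $V_n$. By (5.1) and Tonelli's theorem, the series $\sum_n1_{\{v\notin V_n\}}\int_0^TS[F_n]^\#dt$ converges for almost every $(x,v)$. Consequently,

$$
\int_0^TS[F_n]^\#\,dt\longrightarrow0\quad\text{for a.e. }(x,v).
$$

The definition of the defect gives

$$
F_n^\#(t)+\int_0^tQ^-(F_n,F_n)^\#\,ds=F(0)+\int_0^tQ^+(F_n,F_n)^\#\,ds+\int_0^tS[F_n]^\#\,ds.
$$

By monotone convergence, for almost every $(x,v)$ and all $t$,

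$$
f^\#(t)+\int_0^tQ^-(f,f)^\#\,ds=F(0)+\int_0^tQ^+(f,f)^\#\,ds\quad\text{in }[0,\infty].\tag{5.2}
$$

We check that both sides are finite. By (2.2), $\int_0^T\!\int_\Omega A[f]\,dx\,dt\lesssim\langle v\rangle$. Hence $\Lambda=\int_0^TA[f]^\#dt$ is finite for almost every $(x,v)$. Since $DF_n\ge-A[f]F_n$,

$$
F_n^\#(t)\le e^\Lambda F_n^\#(T)\le e^\Lambda f^\#(T),
$$

and the right-hand side is finite almost everywhere. Thus $f^\#$ is bounded in time on almost every characteristic, and $Q^-(f,f)^\#$ is integrable there. By (5.2), so is $Q^+(f,f)^\#$. Therefore $f$ is a mild solution.

**3. Renormalization.** It is enough to treat $0<\theta<1$. By (2.2) and Hölder's inequality in $v$,

$$
\int\frac{Q^-(f,f)}{(1+f)^\theta}\,dv\lesssim\varrho[f]\int\langle v\rangle\,m^{\frac{1-\theta}2}\bigl(fm^{-1/2}\bigr)^{1-\theta}dv\lesssim\varrho[f]^{2-\theta}.
$$

This is integrable in $(t,x)$, because $\|f\|_{X_{2-\theta}}<\infty$.

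Let $\beta_\theta(z)=\int_0^z(1+s)^{-\theta}ds$, so that $0\le\beta_\theta(z)\le z$. Apply the chain rule to $\beta_\theta(f^\#)$ and integrate, first in $t$ and then in $(x,v)$. This gives

$$
\int_Z\frac{Q^+(f,f)}{(1+f)^\theta}\le\iint f(T)+\int_Z\frac{Q^-(f,f)}{(1+f)^\theta}<\infty,
$$

which is (1.6).

If $|\beta'(z)|\lesssim(1+z)^{-\theta}$, the chain rule gives $\partial_t\beta(f^\#)=(\beta'(f)Q(f,f))^\#$ on almost every characteristic. The right-hand side belongs to $L^1(Z)$ by (1.6). Integration against a test function yields (1.4). ∎

## 6. Proof of the Main Theorems

It remains to prove the converse in Theorem 1.2, to construct a supersolution with a prescribed datum, and to verify sharpness.

**Proof of Theorem 1.2.** If (i) holds, choose $\lambda$ so that $F\in\mathcal S$ and apply Proposition 5.2 with $\varepsilon=1/n$. This gives (ii) and all the additional assertions.

Assume (ii), and fix $0\le s<t\le T$. Let $\Lambda_n(\tau)=\int_0^\tau A[f_n]^\#$ and $\Lambda(\tau)=\int_0^\tau A[F]^\#$. Since $f_n$ is a mild solution,

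$$
e^{\Lambda_n(t)}f_n^\#(t)-e^{\Lambda_n(s)}f_n^\#(s)=\int_s^te^{\Lambda_n}Q^+(f_n,f_n)^\#\,d\tau\quad\text{for a.e. }(x,v).
$$

By (ii), $A[f_n]\to A[F]$ in $L^1([0,T]\times\Omega\times\{|v|\le R\})$ for each $R$. Passing to a subsequence, we may assume that $\Lambda_n\to\Lambda$ uniformly in time for almost every $(x,v)$. We may also assume that $f_n\to F$ almost everywhere on $Z$ and on the two time slices $s$ and $t$.

Fatou's lemma, applied first to the collision integral and then to the time integral, gives

$$
e^{\Lambda(t)}F^\#(t)-e^{\Lambda(s)}F^\#(s)\ge\int_s^te^\Lambda Q^+(F,F)^\#\,d\tau.
$$

By continuity, this holds for every $(x,v)$. Dividing by $t-s$ and letting $t\downarrow s$ proves (i). ∎

**Proof of Theorem 1.1.** **1. A supersolution with datum $f_0$.** Choose $\lambda$ so small that $f_0\lesssim m(0)^5$, and put

$$
g(t,x,v)=f_0(x-tv,v),\qquad\mathcal M=e^{v_1}m^2.
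$$

Since $Dm\ge0$, we have $g\lesssim m^5\lesssim\mathcal M^2$. Also $\langle v\rangle\mathcal M\lesssim m\le1$ and $D\mathcal M\ge2c_1\langle v\rangle^2\mathcal M$. Both $\mathcal M$ and $\mathcal M^2$ are Maxwellians in $v$. Hence

$$
Q(\mathcal M,\mathcal M)=0,\qquad Q^+(g,g)\lesssim\langle v\rangle\mathcal M^2\lesssim\mathcal M,\qquad Q^+(g,\mathcal M)\lesssim\langle v\rangle\mathcal M.
$$

Take $N\ge2$ so large that $g\le(N-1)\mathcal M$, and define

$$
F=(1-\vartheta)g+\vartheta N\mathcal M,\qquad\vartheta(t)=1-e^{-Lt}.
$$

Then $F(0)=f_0$. Using $Dg=0$ and expanding $Q(F,F)$, we find

$$
DF\ge\bigl(L(1-\vartheta)+2c_1\vartheta\langle v\rangle^2\bigr)\mathcal M,\qquad Q(F,F)\le C_N(1-\vartheta)\bigl(1+\vartheta\langle v\rangle\bigr)\mathcal M,
$$

with $C_N$ independent of $L$. By Young's inequality,

$$
C_N(1-\vartheta)\vartheta\langle v\rangle\le2c_1\vartheta\langle v\rangle^2+C_N'(1-\vartheta).
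$$

Thus $F\in\mathcal S$ when $L$ is large. We also arrange that $\vartheta(T)\ge\frac12$.

**2. Failure of the conservation laws and of the $H$-theorem.** Let $f$ be given by Proposition 5.2 with $\varepsilon=1$. It has all the stated integrability properties. For $\varphi\in\{1,v_1,|v|^2\}$,

$$
\iint\varphi f(T)=\vartheta(T)N\iint\varphi\,\mathcal M(T)+O(1),
$$

where $O(1)$ is uniform in $N$. The three integrals of $\mathcal M(T)$ are positive, so the left-hand sides tend to $+\infty$ with $N$.

For the entropy, use $z\ln z\ge z\ln z'-z'$ with $z'=Nm(T)$, together with $|\ln m|\le2m^{-1/2}$. Since $\|f\|_{X_1}\lesssim N$,

$$
\iint f(T)\ln f(T)\ge\ln N\iint f(T)-2\|f\|_{X_1}-N\iint m(T)\ge cN\ln N-CN.
$$

All four quantities therefore exceed $K$ when $N$ is large.

**3. Sharpness.** Let $f$ be any renormalized solution. For almost every $(t,x)$,

$$
\int Q^+(f,f)\,dv=\int Q^-(f,f)\,dv\lesssim\Bigl(\int\langle v\rangle f\,dv\Bigr)^2.
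$$

Thus (1.5) with $q=2$ implies (1.6) with $\theta=0$, that is, $Q^\pm(f,f)\in L^1(Z)$.

In that case, take $\beta(z)=n\ln(1+z/n)$ in (1.4) and let $n\to\infty$. Dominated convergence gives $Df=Q(f,f)$ in distributions. Since $\langle v\rangle f$ and $Q^\pm(f,f)$ are integrable, we may integrate in $v$ to obtain

$$
\partial_t\int f\,dv+\nabla_x\cdot\int vf\,dv=0.
$$

The flux is integrable and $f\in C([0,T];L^1)$, so the total mass is constant. ∎

## Appendix A. Collision Estimates

For fixed $u\ne v$, the image of the measure $|(v-u)\cdot\omega|\,d\omega$ under $\omega\mapsto v'$ is uniform on the sphere with diameter $[u,v]$. The point $u'$ is antipodal to $v'$ on this sphere. Hence $Q^+(f,g)=Q^+(g,f)$.

Put $a=v'-v$ and $b=u'-v$. Then $a$ is parallel to $\omega$, $b\perp\omega$, and $u-v=a+b$. Polar coordinates in $a$ give Carleman's formula

$$
Q^+(f,g)(v)=2\int_{\mathbb R^3}\frac{f(v+a)}{|a|}\int_{a^\perp}|a+b|^{\gamma-1}g(v+b)\,dS(b)\,da.
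$$

For $\bar a\ne0$, we parametrize the plane $a^\perp$ by

$$
b=b(a,s,z)=\Bigl(s\frac{\bar a^\perp}{|\bar a|}-\frac{a_3z}{|\bar a|^2}\,\bar a,\ z\Bigr),\qquad dS(b)=\frac{|a|}{|\bar a|}\,ds\,dz,
$$

where $\bar a^\perp=(-a_2,a_1)$. This yields

$$
Q^+(f,g)(v)=2\int_{\mathbb R^3}\frac{f(v+a)}{|\bar a|}\int_{\mathbb R^2}|a+b|^{\gamma-1}g(v+b)\,ds\,dz\,da.\tag{A.1}
$$

Let $\nu=(1-\gamma)/2\in[0,\frac12]$. Since $|a+b|^2\ge|\bar a|^2+s^2$,

$$
|a+b|^{\gamma-1}\le|\bar a|^{-\nu}|s|^{-\nu}.\tag{A.2}
$$

**Proof of Lemma 2.1.** At fixed $(t,x)$, the weight $m$ is a constant at most $1$ times $E(v)=e^{-\tau|v|^2}$, with $\tau\in[\lambda,2\lambda]$. It therefore suffices to prove the estimates with $E$ in place of $m$.

Given $a$, let $b_0=b(a,s_0,z_0)$ minimize $|v+b|$ over $a^\perp$. Then

$$
|v+b|^2\ge|v+b_0|^2+(s-s_0)^2+(z-z_0)^2.
$$

Since $a\perp b_0$, we also have

$$
|v+a|^2+|v+b_0|^2=|v|^2+|v+a+b_0|^2\ge|v|^2.
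$$

Thus $E(v+b_0)\le\min\{1,E(v)/E(v+a)\}$. Integrating in $s$ and $z$ in (A.1), and using (A.2), we obtain for $f\ge0$

$$
Q^+(f,r_2E)(v)\lesssim\|r_2\|_*\int_{\mathbb R^3}\frac{f(v')}{|\bar v'-\bar v|^{1+\nu}}\min\Bigl\{1,\frac{E(v)}{E(v')}\Bigr\}\,dv'.\tag{A.3}
$$

The integral of $|\bar v'-\bar v|^{-1-\nu}$ over any disc of radius $R\ge1$ is $O(R)$. Taking $f=r_11_{\{|v|\le R\}}$ in (A.3) therefore proves (2.5).

Next take $f=r_1E$ with $r_1\in L^1$. The integral in (A.3) is at most

$$
\|r_1\|_{L^1}E(v)\int_{\mathbb R^2}\frac{\min\{1,e^{-\tau(|\bar v'|^2-|v|^2)}\}}{|\bar v'-\bar v|^{1+\nu}}\,d\bar v'.
$$

In the last integral, the disc $|\bar v'|\le2\langle v\rangle$ contributes $O(\langle v\rangle)$. Outside this disc, the denominator is at least $1$ and the numerator is at most $e^{-3\tau|\bar v'|^2/4}$, so the contribution is $O(1)$.

This proves the required bound for the $L^1$ part of $r_1$. By symmetry, it also holds for the $L^1$ part of $r_2$. For the two $L^\infty$ parts, use $Q^+(E,E)=EA[E]\lesssim\langle v\rangle E$. Estimate (2.4) follows by bilinearity. ∎

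**Proof of Lemma 2.2.** Write $\mu_M(v)=\tilde\eta(\bar v)\,k_M(v_3-\xi_3)$, where $k_M(z)=M^9\chi^4(M^9z)$ is an approximate identity. By (A.1),

$$
Q^+(\mu_M,\mu_M)(v)=\iint k_M(v_3+a_3-\xi_3)\,k_M(v_3+z-\xi_3)\,J(\bar v,a_3,z)\,da_3\,dz,
$$

where

$$
J(\bar v,a_3,z)=2\int_{\mathbb R^2}\int_{\mathbb R}\frac{|a+b|^{\gamma-1}}{|\bar a|}\,\tilde\eta(\bar v+\bar a)\,\tilde\eta(\bar v+\bar b)\,ds\,d\bar a.
$$

Suppose $\bar v$ ranges over a bounded set. Because $|\bar b|\ge|s|$, the integrand is then supported in a bounded set of $(\bar a,s)$. By (A.2), it is dominated there by the integrable function $C|\bar a|^{-1-\nu}|s|^{-\nu}$. Hence $J$ is continuous.

The inequality $|v-\xi|^2\le|v'-\xi|^2+|u'-\xi|^2$ shows that the functions $Q^+(\mu_M,\mu_M)$ are supported in a fixed ball. They are therefore uniformly bounded and converge uniformly to $J(\bar v,\xi_3-v_3,\xi_3-v_3)$.

Let $\Psi$ be this limit for $\xi=0$ and $\delta=1$. It is continuous, nonnegative and compactly supported, and $\Psi(0)>0$ because $\eta(0)>0$. Rescaling $\bar a$ and $s$ by $\delta$ shows that the general limit is $\delta^{1+\gamma}\Psi((v-\xi)/\delta)$. Finally,

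$$
A[\mu_M](v)\ge2\pi\inf_{\bar v\in\mathbb R^2}\int_{\mathbb R^2}|\bar v-\bar u|^\gamma\,\tilde\eta(\bar u)\,d\bar u=:c_0>0.\qquad∎
$$

## References

[BV19] T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the Navier–Stokes equation, *Ann. of Math.* 189 (2019), 101–144.

[Car57] T. Carleman, *Problèmes mathématiques dans la théorie cinétique des gaz*, Almqvist & Wiksell, Uppsala, 1957.

[DS09] C. De Lellis and L. Székelyhidi Jr., The Euler equations as a differential inclusion, *Ann. of Math.* 170 (2009), 1417–1436.

[DL89] R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, *Ann. of Math.* 130 (1989), 321–366.

[DL91] R. J. DiPerna and P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, *Arch. Ration. Mech. Anal.* 114 (1991), 47–55.

[Fis17] J. Fischer, Weak–strong uniqueness of solutions to entropy-dissipating reaction–diffusion equations, *Nonlinear Anal.* 159 (2017), 181–207.

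[Lan75] O. E. Lanford III, Time evolution of large classical systems, in *Dynamical Systems, Theory and Applications*, Lecture Notes in Phys. 38, Springer, 1975, 1–111.

[Lio94] P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, *J. Math. Kyoto Univ.* 34 (1994), 391–427, 429–461.

[LM01] P.-L. Lions and N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics II, *Arch. Ration. Mech. Anal.* 158 (2001), 195–211.

[LW02] X. Lu and B. Wennberg, Solutions with increasing energy for the spatially homogeneous Boltzmann equation, *Nonlinear Anal. Real World Appl.* 3 (2002), 243–258.

[MS18] S. Modena and L. Székelyhidi Jr., Non-uniqueness for the transport equation with Sobolev vector fields, *Ann. PDE* 4 (2018), Art. 18.

[Nas54] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954), 383–396.

[Ope26a] OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint, September 2026, github.com/openai/math.

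[Ope26b] OpenAI, Nonuniqueness with local conservation for the hard-sphere Boltzmann equation, preprint, October 2026, github.com/openai/math.

[Sch93] V. Scheffer, An inviscid flow with compact support in space-time, *J. Geom. Anal.* 3 (1993), 343–401.

[Shn97] A. Shnirelman, On the nonuniqueness of weak solution of the Euler equation, *Comm. Pure Appl. Math.* 50 (1997), 1261–1286.

[Vil02] C. Villani, A review of mathematical topics in collisional kinetic theory, in *Handbook of Mathematical Fluid Dynamics*, Vol. I, North-Holland, 2002, 71–305.

[Wen99] B. Wennberg, An example of nonuniqueness for solutions to the homogeneous Boltzmann equation, *J. Stat. Phys.* 95 (1999), 469–477.
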